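\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\makeatletter\@addtoreset{equation}{section}\makeatother

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newenvironment{Proof}
{\begin{trivlist} \item[]{\bf Proof. }}%
{\hspace*{\fill}$\rule{.3\baselineskip}{.35\baselineskip}$\end{trivlist}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{\bf The Painlev\'e II layer of a trapped Bose gas in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
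\maketitle

\begin{abstract}
We consider the ground state of the many-body Schr\"odinger operator for repulsive bosons in a three-dimensional trap of size $L\to\infty$. The interaction is fixed and the density is arbitrary. We prove that, on the scale $L^{1/3}$, the edge of the cloud is completely condensed in the Hastings--McLeod solution of the Painlev\'e II equation. This follows from a local derivation of the Gross--Pitaevskii equations, which covers hard spheres and mixtures and needs no information on the bulk of the gas.
\end{abstract}

\section{Introduction}
A cloud of cold bosonic atoms in a trap $V$ is usually modelled by the Gross--Pitaevskii equation
\begin{equation}\label{GP0}
-\Delta u+(V-\mu)u+8\pi a|u|^2u=0,
\end{equation}
where $\mu$ is the chemical potential and $a$ the scattering length. For a large cloud, $|u|^2$ is close to the Thomas--Fermi density $(\mu-V)_+/(8\pi a)$, except near the surface $\{V=\mu\}$. Dalfovo, Pitaevskii and Stringari \cite{DPS} (see also \cite{FF}) predicted that this surface carries a universal boundary layer. Its profile is the Hastings--McLeod function \cite{HM}, the positive solution of
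\begin{equation}\label{P2}
q''=yq+2q^3,\qquad q(y)\underset{y\to+\infty}{\sim}{\rm Ai}(y),\qquad q(y)\underset{y\to-\infty}{\sim}(-y/2)^{1/2}.
\end{equation}
For ground states of (\ref{GP0}), this was proved by Gallo and Pelinovsky \cite{GP} in harmonic traps and by Karali and Sourdis \cite{KS} in general traps. Two coupled equations were treated by Aftalion, Noris and Sourdis \cite{ANS} and, to all orders, by Gallo \cite{G}.

These works take the Gross--Pitaevskii model as given. They leave open whether the layer is present in the quantum gas itself. Equation (\ref{GP0}) has been derived from the $N$-body problem when $N\to\infty$ with $Na$ fixed \cite{LSY,LS,NRS}, also for mixtures \cite{MNO}, but in this limit the cloud has no sharp edge. If $Na\to\infty$ and the gas stays dilute, the Thomas--Fermi density is known to be correct on the scale of the whole cloud \cite{LSSY}. Condensation has been proved beyond the Gross--Pitaevskii scale \cite{F,J}, and recently in the thermodynamic limit of the homogeneous dilute gas \cite{O1,O2}. All these results require a dilute gas, and to our knowledge none of them resolves the edge.

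Here we prove that the Painlev\'e layer is exact for the many-body ground state in the thermodynamic limit. There is no smallness assumption on the interaction or on the density, and the phase of the bulk plays no role. The physical reason is that the gas is always dilute near its edge. St\'ephan \cite{S} made this observation in dimension one, where it leads to free fermions.

\subsection{Calculation of the edge profile}
We study the operator
\begin{equation}\label{HL}
H_{L,N}=\sum_{i=1}^N\big(-\Delta_i+V(x_i/L)\big)+\sum_{i<j}v(|x_i-x_j|)
\end{equation}
on symmetric functions in $L^2(\R^{3N})$. The trap $V\in\mathcal{C}^1(\R^3)$ tends to $+\infty$ at infinity. A measurable $v:[0,\infty)\to[0,\infty]$ is called {\it repulsive} if it has compact support and if, for some $r_c\geq0$, it equals $+\infty$ on $[0,r_c)$ and is bounded on $[r_c,\infty)$. It is {\it strictly repulsive} if moreover $v\geq c_0$ on $[0,r_1]$ for some $c_0,r_1>0$. Hard spheres are an example. The scattering length $a$ is defined by the radial solution $f^0$ of $2\Delta f^0=vf^0$ in $\{r>r_c\}$ which is continuous on $\R^3$, vanishes on the core and equals $1-a/r$ for large $r$.

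All operators are defined by their quadratic forms. The lowest eigenvalue of $H_{L,N}$ is $E_L(N)$, with $E_L(0)=0$. The density matrices of a normalized state $\Psi$ have kernels
$$\gamma^{(k)}(x_1,\dots,x_k;y_1,\dots,y_k)=\frac{N!}{(N-k)!}\int\Psi(x_1,\dots,x_k,Z)\ov{\Psi(y_1,\dots,y_k,Z)}\,dZ .$$
In the thermodynamic limit, $V$ and $v$ are fixed, $L\to\infty$ and $N$ is of order $L^3$.

Let $V(x_0)=\mu$ and $\nabla V(x_0)\neq0$. We set
$$\ell=\left(\frac{L}{|\nabla V(x_0)|}\right)^{1/3},\qquad \nu=\frac{\nabla V(x_0)}{|\nabla V(x_0)|}.$$
At the point $Lx_0+\ell x$, the trap minus $\mu$ is close to $\ell^{-2}\,\nu\cdot x$. With this linear potential, (\ref{GP0}) is solved by $(4\pi a\ell^2)^{-1/2}q(\nu\cdot x)$. Accordingly, we denote by ${\rm Err}_{k,R}(\Psi,x_0)$ the trace norm of the operator on $L^2(B(0,R)^k)$ with kernel
\begin{equation}\label{err}
(4\pi a\ell^2)^k\,\gamma^{(k)}\big((Lx_0+\ell x_j)_{j\leq k};(Lx_0+\ell y_j)_{j\leq k}\big)-\prod_{j=1}^kq(\nu\cdot x_j)\,q(\nu\cdot y_j).
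\end{equation}

\subsection{Goal and strategy}
Our main result treats both a prescribed chemical potential and a prescribed number of particles.

\begin{theo}\label{main}
Let $v$ be strictly repulsive, and let $k\geq1$ and $R>0$.

{\rm (i)} Let $V(x_0)=\mu$ and $\nabla V(x_0)\neq0$. Let $N_L$ minimize $E_L(N)-\mu N$, and let $\Psi_L$ be any ground state of $H_{L,N_L}$. Then
$${\rm Err}_{k,R}(\Psi_L,x_0)\longrightarrow0\qquad\text{as }L\to\infty.$$

{\rm (ii)} Assume that $\min V=0$ and that $\nabla V\neq0$ wherever $V>0$. Let $c,\delta>0$. For all integers $1\leq N\leq cL^3$ except $o(L^3)$ of them,
$${\rm Err}_{k,R}(\Psi,x_0)\leq\delta$$
for every ground state $\Psi$ of $H_{L,N}$ and every $x_0$ with $V(x_0)=E_L(N)-E_L(N-1)$.
\end{theo}

Thus the position of the edge is known up to $o(L^{1/3})$, the density there is asymptotic to $q(\nu\cdot x)^2/(4\pi a\ell^2)$, and the layer is locally a pure condensate. The interaction enters only through $a$, even if the bulk is a dense liquid or a solid.

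We deduce Theorem \ref{main} from a local statement for $m$ species. A particle is now a point $x$ of $\X=\R^3\times\{1,\dots,m\}$, made of a position and a label $s(x)$. Given repulsive potentials $v_{st}=v_{ts}$ with scattering lengths $a_{st}$, we set $g_{st}=8\pi a_{st}$ and
$$H^\eps_n=\sum_{i=1}^n\big(-\Delta_i+W^\eps(x_i)\big)+\sum_{i<j}v^\eps(x_i,x_j),\qquad v^\eps(x,y)=\frac1{\eps^2}\,v_{s(x)s(y)}\Big(\frac{|x-y|}{\eps}\Big).$$
This operator acts on symmetric functions in $L^2(\X^n)$, and $E^\eps(n)$ is the bottom of its spectrum. The chemical potentials are included in $W^\eps=(W^\eps_s)_s$. We let $\eps\to0$ along a sequence and make three assumptions.
\begin{itemize}
\item[(H1)] Each $W^\eps$ is locally bounded and bounded from below, and $W^\eps(x)\geq-C_0e^{|x|}$ with $C_0$ independent of $\eps$. For $s$ in a set $\A$ of labels, $W^\eps_s$ converges locally uniformly to a continuous function $W_s$. For $s\notin\A$, $W_s^\eps\to+\infty$ locally uniformly.
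\item[(H2)] Every $v_{ss}$ is strictly repulsive, and the matrix $(g_{st})_{s,t\in\A}$ is positive definite.
\item[(H3)] $\Psi^\eps$ is a normalized ground state of $H_N^\eps$ for some $N=N_\eps$, and $E^\eps(N\pm1)\geq E^\eps(N)-\delta_\eps$, where $0\leq\delta_\eps\to0$. (We set $E^\eps(-1)=+\infty$.)
\end{itemize}
No bound on $N_\eps$ is assumed. The limiting equations are
\begin{equation}\label{sys}
\cL_s[u]\,u_s=0\ \text{ in }\R^3\quad(s\in\A),\qquad \cL_s[u]=-\Delta+W_s+\sum_{t\in\A}g_{st}|u_t|^2 .
\end{equation}
A solution $u\in H^1_{\rm loc}$ is called {\it stable} if each $\cL_s[u]$ is nonnegative on $\mathcal{C}_c^\infty(\R^3)$. A solution with positive components is stable, since $\langle\phi,\cL_s[u]\phi\rangle=\int u_s^2|\nabla(\phi/u_s)|^2$.

\begin{theo}\label{local}
Under {\rm (H1)--(H3)}, system (\ref{sys}) has exactly one stable solution $h$ with nonnegative components. Put $h_s=0$ for $s\notin\A$. Let $\gamma^{(k)}_{s_1\dots s_k}$ be the block of the $k$-particle density matrix of $\Psi^\eps$ in which $x_j$ and $y_j$ both have label $s_j$. Then, for every $R>0$,
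$$\eps^k\gamma^{(k)}_{s_1\dots s_k}\longrightarrow|h_{s_1}\otimes\dots\otimes h_{s_k}\rangle\langle h_{s_1}\otimes\dots\otimes h_{s_k}|$$
in trace norm on $L^2(B(0,R)^k)$.
\end{theo}

Here are two further consequences, the first for the harmonic trap of \cite{DPS,GP} and the second for mixtures. A {\it grand canonical ground state} minimizes the energy minus $\mu N$ (or minus $\sum\mu_sN_s$) over all particle numbers.

\begin{cor}\label{cor}
{\rm (a)} Consider one species in the trap $|x|^2$, with interaction $\lambda^{-2}v(\cdot/\lambda)$, where $v$ is strictly repulsive, and with $\mu=\varrho^2$. Let $\varrho\to\infty$ and $\lambda\varrho^{1/3}\to0$. For grand canonical ground states, (\ref{err}) tends to $0$ locally in trace norm, with $Lx_0$ replaced by $\varrho\nu$, $\ell$ by $(2\varrho)^{-1/3}$ and $a$ by $\lambda a$.

{\rm (b)} Consider grand canonical ground states of a mixture with traps $V_s(x/L)$ as in (\ref{HL}) and fixed $v_{st}$ and $\mu_s$. Let $V_s(x_0)\geq\mu_s$ for every $s$, and assume {\rm (H2)} with $\A=\{s:V_s(x_0)=\mu_s\}$. In the variable $x$ of $Lx_0+L^{1/3}x$, the conclusion of Theorem \ref{local} holds with $\eps=L^{-1/3}$ and $W_s=\nabla V_s(x_0)\cdot x$.
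\end{cor}

\begin{rem}
In {\rm (a)}, the only condition is that the range of the interaction is small compared with the width of the layer. Diluteness at the centre of the trap would require $\lambda\varrho\to0$.
\end{rem}

\begin{rem}
We obtain no rate of convergence. The exceptional set in Theorem \ref{main}{\rm (ii)} appears because we do not know that $E_L$ is convex. Corollary \ref{cor}{\rm (b)} covers the outer turning point of \cite{G} and coinciding turning points. It does not cover the inner one, where the other species is not dilute.
\end{rem}

The known derivations of (\ref{GP0}) for ground states compare upper and lower bounds on the total energy. This cannot work here. The layer carries an energy of order $L$, whereas the bulk energy, of order $L^3$, is not known even to leading order. We use only the fact that adding or removing one particle does not lower the energy.

The removal inequality first gives local bounds which ignore the rest of the cloud. They allow us to define a random limiting field $u$, a local version of the Wigner or de Finetti measures of \cite{AN,LNR}. Next, we multiply the creation operator by the Jastrow factor of the added particle, an idea which goes back to Dyson's trial state \cite{D}. The commutator of this operator with the Hamiltonian produces the left-hand side of (\ref{sys}). The costs of adding and of removing a particle turn out to be opposite at leading order. Both are nonnegative, so both vanish, and this forces $u$ to solve (\ref{sys}). Finally, the positivity of the ground state excludes vortices and shows that $|u|$ is also a solution. A uniqueness lemma identifies it.

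\subsection{Organization of the paper}
Section \ref{apriori} contains the local bounds and the construction of $u$. The commutator is computed in Section \ref{dressed}. Theorem \ref{local} is proved in Section \ref{prooflocal}, and Theorem \ref{main} and Corollary \ref{cor} in Section \ref{proofmain}.

\paragraph{Notations.}
\begin{itemize}
\item For points of $\X$, the expressions $|x|$, $x-y$ and $\nabla$ refer to positions, and integrals include the sum over labels. A ball of $\X$ is a ball of $\R^3$ with all labels.
\item In Sections \ref{apriori} to \ref{prooflocal}, we assume (H1)--(H3), $\eps$ is small, $\Psi=\Psi^\eps$ and $\langle G\rangle=\int G|\Psi|^2$. Constants do not depend on $\eps$. Scalar products are antilinear on the left.
\item For a configuration $X=(x_1,\dots,x_n)$ we put
$$\zeta(x)=e^{-4|x|},\qquad\cN=\eps\sum_i\zeta(x_i),\qquad U_i=\sum_{j\neq i}v^\eps(x_i,x_j).$$
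\item $A\lesssim B$ means $A\leq C(1+\cN)^kB$ for some constants $C$ and $k$.
\end{itemize}

\section{A priori estimates}\label{apriori}
Let $K$ be the sesquilinear form of $H^\eps_n-E^\eps(N)$, for any $n$, extended to functions which need not be symmetric. We write $K(\Xi)=K(\Xi,\Xi)$. Replacing $\Xi$ by the square root of the symmetrization of $|\Xi|^2$ does not increase the energy. Hence (H3) gives
\begin{equation}\label{K1}
K(\Xi)\geq-\delta_\eps\|\Xi\|^2\qquad\text{for all }\Xi\text{ with }N\pm1\text{ variables}.
\end{equation}
For every $\Theta$ with $N$ variables and every bounded real Lipschitz function $G$, the eigenvalue equation gives
\begin{equation}\label{K2}
K(\Theta,\Psi)=0,\qquad K(G\Psi)=\Big\langle\sum_j|\nabla_jG|^2\Big\rangle .
\end{equation}

\subsection{Energy in a small cube}
We use a rough form of the cell method of Lieb and Yngvason \cite{LY}.

\begin{lem}\label{cube}
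There is $c>0$ such that, for $k\geq2$ particles of the same species in a cube $Q$ of side $\eps^{1/3}$ and every $\Xi\in H^1(Q^k)$,
$$\sum_{i=1}^k\int_{Q^k}\big(|\nabla_i\Xi|^2+U_i|\Xi|^2\big)\geq ck^2\int_{Q^k}|\Xi|^2.$$
\end{lem}

\begin{Proof}
Let $Q'$ be a cube of side $\sigma\geq\eps r_1/2$ and let $y\in Q'$. We claim that
\begin{equation}\label{two}
\int_{Q'}\big(|\nabla\xi|^2+v^\eps(x,y)|\xi|^2\big)dx\geq\frac{c\,\eps}{\sigma^3}\int_{Q'}|\xi|^2.
\end{equation}
Let $\bar\xi$ be the mean of $\xi$, so that $\|\xi-\bar\xi\|_{L^6(Q')}\leq C\|\nabla\xi\|_{L^2(Q')}$. The set $Q'\cap B(y,\eps r_1)$ has volume of order $\eps^3$, and $v^\eps\geq c_0\eps^{-2}$ on it. Averaging $|\bar\xi|^2\leq2|\xi|^2+2|\xi-\bar\xi|^2$ over this set, we see that $\eps|\bar\xi|^2$ is at most $C$ times the left-hand side of (\ref{two}). The Poincar\'e inequality then gives (\ref{two}).

Put $p=\lfloor(k/2)^{1/3}\rfloor$ and $p_0=\lceil2\eps^{-2/3}/r_1\rceil$. If $p<p_0$, divide $Q$ into $p^3$ equal cubes and fix the cube of each particle. At least $k-p^3\geq k/2$ particles share their cube with another one. By (\ref{two}), each of them contributes at least $cp^3\geq ck/16$.

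If $p\geq p_0$, divide $Q$ into $p_0^3\leq k/2$ equal cubes. Their diameter is less than $\eps r_1$, so that $\sum U_i\geq c_0\eps^{-2}(k^2/p_0^3-k)\geq ck^2$ pointwise.
\end{Proof}

\subsection{Local bounds on the ground state}
We measure the local energy by
$$\cE(\Xi)=\eps\sum_i\int\zeta(x_i)\big(|\nabla_i\Xi|^2+U_i|\Xi|^2\big).$$
A family $\Xi=\Xi^\eps$ of symmetric functions, with any number of variables, is {\it tempered} if $\|(1+\cN)^k\Xi\|$ is bounded for each $k$. It is {\it admissible} if, in addition, $\Xi$ lies in the form domain and $\cE((1+\cN)^k\Xi)$ is bounded for each $k$. Since
\begin{equation}\label{gradN}
\sum_j|\nabla_j\cN|^2\leq16\eps\cN,
\end{equation}
it makes no difference whether the weight is placed inside or outside the gradients.

\begin{prop}\label{bounds}
$\Psi$ is admissible, and there is $M$ such that $\limsup_{\eps\to0}\langle\cN^k\rangle\leq M^k$ for every $k$. Moreover, $\langle\eps\sum_i\zeta(x_i)W^\eps_+(x_i)\rangle\leq C$.
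\end{prop}

\begin{Proof}
We may assume that $N\geq1$. Let $k\geq0$, $\Xi=\cN^k\Psi$ and $\chi=\zeta(x_1)^{1/2}$. We apply (\ref{K1}) in the variables $x_2,\dots,x_N$, and then (\ref{K2}):
$$\int|\nabla_1(\chi\Xi)|^2+\big(W^\eps(x_1)+U_1-\delta_\eps\big)\chi^2|\Xi|^2\leq K(\chi\Xi)=\Big\langle\sum_j|\nabla_j(\chi\cN^k)|^2\Big\rangle.$$
Multiply by $\eps N$. Using symmetry, $|\nabla\chi|\leq2\chi$, (\ref{gradN}) and (H1), we get
\begin{equation}\label{remove}
\frac12\cE(\Xi)+\int\eps\sum_i\zeta(x_i)W_+^\eps(x_i)|\Xi|^2\leq C\int\eps\sum_i\zeta(x_i)e^{|x_i|}|\Xi|^2+32\eps k^2\|\Xi\|^2 .
\end{equation}
Tile each copy of $\R^3$ in $\X$ by cubes $Q$ of volume $\eps$ and centres $x_Q$. Let $k_Q$ be the number of particles in $Q$ and $\Sigma=\eps\sum_Q\zeta(x_Q)k_Q^2$. Lemma \ref{cube} gives $\cE(\Xi)\geq\int(c\Sigma-C\cN)|\Xi|^2$. Since $\eps\sum_Q\zeta(x_Q)e^{2|x_Q|}\leq C$, the Cauchy--Schwarz inequality gives
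$$\cN\leq\eps\sum_i\zeta(x_i)e^{|x_i|}\leq C\,\Sigma^{1/2}.$$
The first term on the right of (\ref{remove}) can therefore be absorbed, and
$$\cE(\cN^k\Psi)+\langle\cN^{2k+2}\rangle+\Big\langle\cN^{2k}\,\eps\sum_i\zeta(x_i)W^\eps_+(x_i)\Big\rangle\leq C(1+\eps k^2)\langle\cN^{2k}\rangle,$$
with $C$ independent of $k$. All claims follow by induction on $k$.
\end{Proof}

\subsection{The limiting field}
Let $\alpha_x$ be $\sqrt\eps$ times the annihilation operator at $x$. For $\Xi$ with $n+1$ variables,
$$(\alpha_x\Xi)(X)=\sqrt{\eps(n+1)}\ \Xi(x,X),\qquad\alpha(\phi)=\int\ov{\phi(x)}\,\alpha_x\,dx .$$
Then $[\alpha(\phi),\alpha^*(\psi)]=\eps\langle\phi,\psi\rangle$ and
\begin{equation}\label{alphabound}
\|\alpha(\phi)\Xi\|\leq\|\zeta^{-1/2}\phi\|\,\|\cN^{1/2}\Xi\|.
\end{equation}

\begin{prop}\label{field}
Along a subsequence, there is a random function $u\in H^1_{\rm loc}(\X)$ such that, for every $k$ and every ball $S$,
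\begin{equation}\label{dF}
\eps^k\gamma^{(k)}\longrightarrow\E\,|u^{\otimes k}\rangle\langle u^{\otimes k}|\quad\text{in trace norm on }L^2(S^k).
\end{equation}
Its law is invariant under $u\mapsto e^{i\theta}u$, and $\E\int_S|\nabla u|^2<\infty$. Almost surely, $\int\zeta|u|^2\leq M$ and $u_s=0$ for $s\notin\A$.
\end{prop}

\begin{Proof}
Let $(e_i)$ be an orthonormal basis of $L^2(\X)$ and $\alpha_i=\alpha(\zeta^{1/2}e_i)$. The expectation in $\Psi$ of any product of the $\alpha_i$ and $\alpha_i^*$ is bounded, and it changes by $O(\eps)$ when the factors are reordered. After a diagonal extraction, the limits define a linear functional $\Lambda$ on polynomials in commuting variables $z_i,\bar z_i$, with
$$\Lambda(1)=1,\qquad\Lambda(|p|^2)\geq0,\qquad\Lambda\Big(\big(\textstyle\sum_{i\leq I}|z_i|^2\big)^k\Big)\leq M^k .$$
The last bound holds because the Wick ordered $k$-th power of $\sum_{i\leq I}\alpha_i^*\alpha_i$ is at most $\cN^k$. Iterating the Cauchy--Schwarz inequality gives $\Lambda(|z_ip|^2)\leq M\Lambda(|p|^2)$. The multiplications by $z_i$ are thus commuting bounded normal operators for the scalar product $\Lambda(\bar pp')$. By the spectral theorem, $\Lambda$ is the expectation for a random sequence $(z_i)$ with $\sum|z_i|^2\leq M$.

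Put $u=\zeta^{-1/2}\sum z_ie_i$. Its law is phase invariant, because products which change the number of particles have zero expectation. By (\ref{alphabound}) and density, (\ref{dF}) holds in the weak operator sense.

By admissibility, $\eps^k{\rm Tr}\big((1-\Delta)\gamma^{(k)}\big)$ is bounded, where $\Delta$ is the Neumann Laplacian on $S^k$. As $\Delta$ has compact resolvent, the convergence holds in trace norm. The bound on $\nabla u$ follows by lower semicontinuity. The last claim follows from the bound on $W_+^\eps$ in Proposition \ref{bounds}.
\end{Proof}

We shall use (\ref{dF}) in the following form. Let $P$ be a product of Wick polynomials in $\alpha_x^*,\alpha_x$ whose kernels are bounded operators localized in a ball. Let $P(u)$ be obtained by replacing $\alpha_x$ by $u(x)$ and $\alpha_x^*$ by $\ov{u(x)}$. Then
\begin{equation}\label{wick}
\langle\Psi,P\Psi\rangle\longrightarrow\E\,P(u).
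\end{equation}
Indeed, Wick ordering $P$ costs $O(\eps)$. The terms which conserve the number of particles converge by (\ref{dF}), and the others vanish on both sides. Note that multiplication by $\eps\sum_j\chi(x_j)=\int\chi(x)\alpha_x^*\alpha_xdx$ is an allowed factor if $\chi$ is bounded with compact support.

\section{Adding and removing one particle}\label{dressed}
In this section we fix $s\in\A$ and a real function $\phi\in\mathcal{C}_c^\infty(\R^3)$. The variable $x$ has label $s$, and $S$ is a ball containing the $1$-neighbourhood of ${\rm Supp}\,\phi$.

\subsection{The dressed operators}
Let $b=\eps^{9/10}$. Given $X=(x_1,\dots,x_n)$, denote by $f^0_j$ and $a_j$ the scattering solution and the scattering length of $v_{s\,s(x_j)}$. We set $g_j=8\pi a_j$, $v_j=v^\eps(x,x_j)$ and
$$f_j(x)=\min\left(1,\frac{f_j^0(|x-x_j|/\eps)}{f_j^0(b/\eps)}\right),\qquad F(x,X)=\prod_{j=1}^nf_j(x).$$
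The function $f_j$ is Lipschitz, $0\leq f_j\leq1$, and $f_j=1$ outside $B(x_j,b)$. Since $r^2(f^0_j)'(r)$ is nonnegative and increases to $a_j$,
\begin{equation}\label{gradf}
|\nabla f_j|\leq\frac{C\eps}{|x-x_j|^2}\mathbf{1}_{B(x_j,b)},\qquad\|\nabla f_j\|_{L^1}\leq C\eps b,\qquad\|\nabla f_j\|_{L^{6/5}}\leq C\eps b^{1/2}.
\end{equation}
Let $\sigma_b$ be the uniform probability measure on $\{|z|=b\}$. For $\xi\in H^1_{\rm loc}$ vanishing on the hard core around $x_j$, the scattering equation gives
\begin{equation}\label{scat}
\int\big(2\nabla f_j\cdot\nabla\xi+v_jf_j\xi\big)dx=\frac{\eps g_j}{1-\eps a_j/b}\int\xi(x_j+z)\,d\sigma_b(z).
\end{equation}
In particular,
\begin{equation}\label{scaten}
\int\big(2|\nabla f_j|^2+v_jf_j^2\big)dx=\eps g_j\big(1+O(\eps/b)\big).
\end{equation}
We define the dressed annihilation operator $\beta=\beta_s(\phi)$ by
$$(\beta\,\Xi)(X)=\int\phi(x)F(x,X)\Phi(x,X)\,dx,\qquad\Phi(x,X)=(\alpha_x\Xi)(X).$$
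For $\Theta$ with $n$ variables, $\beta^*\Theta$ is $\sqrt{\eps(n+1)}$ times the symmetrization of $\phi(x)F(x,X)\Theta(X)$. Taking $F=1$ gives the undressed operator $\alpha=\alpha_s(\phi)$.

Let $J=\{j:x_j\in S\}$. Only these particles affect $F$ on ${\rm Supp}\,\phi$, and
\begin{equation}\label{vol}
\#J\lesssim\eps^{-1},\qquad\int_{{\rm Supp}\,\phi}|1-F|^2dx\lesssim b^3/\eps .
\end{equation}
Let $J'$ be the set of those $j\in J$ for which $|x_j-x_k|<2b$ for some other $k\in J$. If $\Theta$ is admissible, then
\begin{equation}\label{Th1}
\int\sum_{j\in J}|\nabla_j\Theta|^2=O(\eps^{-1}),\qquad\int\sum_{j\neq k\in J}\frac{|\Theta|^2}{|x_j-x_k|^2}=O(\eps^{-2}),
\end{equation}
\begin{equation}\label{Th2}
\int\#J'\,|\Theta|^2=O\big((b^3/\eps)^{2/3}\eps^{-1}\big)=O(\eps^{2/15}).
\end{equation}
The first bound comes from the definition, and the second from Hardy's inequality in $x_j\in S$. For the third, fix the particles other than $x_j$. The positions $x_j$ for which $j\in J'$ form a set of volume $\lesssim b^3/\eps$, and we use H\"older's inequality and $H^1(S)\subset L^6(S)$.

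If $\Xi$ is admissible, its symmetry gives
\begin{equation}\label{Ph}
\iint_{x\in S}\Big(|\Phi|^2+|\nabla_x\Phi|^2+\sum_jv_j|\Phi|^2\Big)=O(1),\qquad\iint_{x\in S}\sum_{j\in J}|\nabla_j\Phi|^2=O(\eps^{-1}).
\end{equation}
Moving, adding or removing one particle changes $1+\cN$ by a factor at most $2$. Hence (\ref{Th1})--(\ref{Ph}) remain true with any power of $1+\cN$ in the integrals. The factors hidden in $\lesssim$ are therefore harmless.

\begin{lem}\label{stable}
The operators $\alpha,\alpha^*,\beta,\beta^*$ preserve tempered families, and $\beta,\beta^*$ preserve admissible families. If $\Xi$ is tempered, then $(1+\cN)^k(\beta-\alpha)\Xi$ and $(1+\cN)^k(\beta^*-\alpha^*)\Xi$ tend to $0$ in norm for every $k$.
\end{lem}

\begin{Proof}
By the Cauchy--Schwarz inequality and (\ref{vol}),
$$|\beta\Xi|^2\leq C\int_S|\Phi|^2dx,\qquad|(\beta-\alpha)\Xi|^2\lesssim\frac{b^3}{\eps}\int_S|\Phi|^2dx .$$
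This proves the weighted $L^2$ statements for $\alpha$ and $\beta$. Next,
$$\nabla_j(\beta\Xi)=\int\phi F\nabla_j\Phi\,dx+\int\phi\,\Phi\nabla_jF\,dx.$$
By the same inequality and symmetry, the first term and $U_j|\beta\Xi|^2$ contribute to $\cE(\beta\Xi)$ at most $C$ times the integral defining $\cE(\Xi)$, with an extra weight $\cN$. The second term vanishes for $j\notin J$. Otherwise it is at most $C\eps b^{1/2}\|\Phi\|_{L^6(S)}$ by (\ref{gradf}), and (\ref{Ph}) applies. Powers of $1+\cN$ can be inserted throughout.

For the adjoint, put $Y=\phi F\Theta$, and let $\hat X_i$ be $(x_0,\dots,x_n)$ without $x_i$. Then
$$\beta^*\Theta=\sqrt{\frac{\eps}{n+1}}\sum_{i=0}^nY(x_i,\hat X_i),$$
and the number of nonzero terms is $\lesssim\eps^{-1}$. If $\partial$ is the identity or a gradient, it follows that
$$|\partial\beta^*\Theta|^2\lesssim\frac1{n+1}\sum_i|\partial\,Y(x_i,\hat X_i)|^2.$$
It is thus enough to bound the weighted norms and energies of $Y$. Apart from those of $\Theta$, they involve only
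$$\eps\int\phi^2\Big(|\nabla_xF|^2+\sum_j|\nabla_jF|^2+\sum_jv_jF^2\Big)dx\leq C\eps(1+\#J)\sum_{j\in J}\int\big(|\nabla f_j|^2+v_jf_j^2\big)dx\lesssim1 .$$
The $L^2$ statements for $\alpha^*$ and $\beta^*-\alpha^*$ follow by replacing $F$ with $1$ and with $F-1$.
\end{Proof}

\subsection{Calculation of the commutator}
For $0<\eta<1$, let $\omega_\eta$ be a smooth radial probability density supported in $\{\eta/2\leq|z|\leq\eta\}$. We define
$$(D_\eta\Xi)(X)=\int\Big(-\Delta\phi+W_s\phi+\phi(x)\,\eps\sum_jg_j\omega_\eta(x-x_j)\Big)\Phi(x,X)\,dx .$$
This operator preserves tempered families. It is an allowed factor in (\ref{wick}), with symbol
\begin{equation}\label{symb}
d_\eta(u)=\int\Big(-\Delta\phi+W_s\phi+\phi\sum_tg_{st}\,\omega_\eta*|u_t|^2\Big)u_s .
\end{equation}

\begin{prop}\label{comm}
Let $\Theta$ and $\Xi$ be admissible, with $n$ and $n+1$ variables. There is $C$, independent of $\eta$, such that
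$$\limsup_{\eps\to0}\big|K(\beta^*\Theta,\Xi)-K(\Theta,\beta\Xi)-\langle\Theta,D_\eta\Xi\rangle\big|\leq C\sqrt\eta .$$
\end{prop}

\begin{Proof}
Since $\Xi$ is symmetric, $K(\beta^*\Theta,\Xi)=K(\phi F\Theta,\Phi)$. When we subtract $K(\Theta,\beta\Xi)$, the constant $E^\eps(N)$ and all potentials which do not involve $x$ cancel exactly. Using $\nabla_xF=-\sum_j\nabla_jF$, we are left with $I_1+I_2+I_3$, where
\begin{align*}
I_1&=\iint\ov\Theta\,F\,\big(\nabla\phi\cdot\nabla_x\Phi+W^\eps_s\phi\Phi\big),\\
I_2&=\sum_j\iint\phi\,\ov\Theta\,\big(\nabla_jF\cdot(\nabla_j-\nabla_x)\Phi+v_jF\Phi\big),\\
I_3&=-\sum_j\iint\phi\,\Phi\,\nabla_jF\cdot\nabla_j\ov\Theta .
\end{align*}

\paragraph{1$^{\rm st}$ step: $I_1$ and $I_3$.}
By (\ref{vol}), (\ref{Ph}) and (H1),
$$I_1=\iint\ov\Theta\,\Phi\,(-\Delta\phi+W_s\phi)+o(1).$$
By (\ref{gradf}), (\ref{Th1}), (\ref{Ph}) and the Sobolev inequality,
\begin{align}
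\iint_{x\in S}\sum_{j\in J}|\Phi|\,|\nabla f_j|\,\big(|\nabla_j\Theta|+|\Theta|\big)&\leq C\eps b^{1/2}\int\|\Phi\|_{L^6(S)}\sum_{j\in J}\big(|\nabla_j\Theta|+|\Theta|\big)dX\nonumber\\
&=O(b^{1/2}).\label{small}
\end{align}
As $|\nabla_jF|\leq|\nabla f_j|$, this shows that $I_3\to0$.

\paragraph{2$^{\rm nd}$ step: reduction of $I_2$ to pairs.}
We replace $F$ by $f_j$ in the $j$-th term of $I_2$. This changes nothing unless $j\in J'$. For such $j$, we have $|\nabla_j(F-f_j)|\leq|\nabla f_j|$ and $|F-f_j|\leq f_j$. By the Cauchy--Schwarz inequality, (\ref{scaten}), (\ref{Th2}) and (\ref{Ph}), the error is at most
$$C\Big(\eps\int\#J'|\Theta|^2\Big)^{1/2}\Big(\iint_{x\in S}\sum_{j\in J}\big(|\nabla_j\Phi|^2+|\nabla_x\Phi|^2+v_j|\Phi|^2\big)\Big)^{1/2}=O(\eps^{1/15}).$$
The $j$-th term is now
$$\iint\phi\,\ov\Theta\,\big(\nabla f_j\cdot(\nabla_x-\nabla_j)\Phi+v_jf_j\Phi\big).$$
Write $\nabla_x-\nabla_j=2\nabla_x-(\nabla_x+\nabla_j)$. Since $\nabla f_j$ is a bounded function of $x-x_j$, we can integrate $\nabla_x+\nabla_j$ by parts without differentiating it. The term becomes
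$$\iint\ov\Theta\,\big(2\nabla f_j\cdot\nabla_x(\phi\Phi)+v_jf_j\phi\Phi\big)+\iint\Phi\,\nabla f_j\cdot\big(\phi\nabla_j\ov\Theta-\ov\Theta\nabla\phi\big).$$
The sum over $j$ of the last integrals tends to $0$ by (\ref{small}). For almost every $X$, the function $\phi\Phi$ vanishes on the hard cores, so (\ref{scat}) applies:
\begin{equation}\label{I2}
I_2=\int\ov\Theta\ \eps\sum_{j\in J}\frac{g_j}{1-\eps a_j/b}\int(\phi\Phi)(x_j+z,X)\,d\sigma_b(z)\,dX+o(1).
\end{equation}

\paragraph{3$^{\rm rd}$ step: from the scale $b$ to the scale $\eta$.}
For $b<\eta/2$, the radial field $e$ with ${\rm div}\,e=\omega_\eta-\sigma_b$ satisfies $|e(z)|\leq|z|^{-2}\mathbf{1}_{b\leq|z|\leq\eta}$. Hence $\|e\|_{L^2}^2\leq C/b$ and
$$\int|e(x-x_j)|\,|e(x-x_k)|\,dx\leq\frac{C\,\mathbf{1}_{|x_j-x_k|\leq2\eta}}{|x_j-x_k|}\leq\frac{C\eta}{|x_j-x_k|^2}.$$
Replacing $\sigma_b$ by $\omega_\eta$ in (\ref{I2}) therefore costs at most
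$$C\eps\int|\Theta|\,\|\nabla_x(\phi\Phi)\|_{L^2_x}\Big(\frac{\#J}{b}+\sum_{j\neq k\in J}\frac{\eta}{|x_j-x_k|^2}\Big)^{1/2}dX\leq C\Big(\frac\eps b+\eta\Big)^{1/2},$$
by (\ref{Th1}) and (\ref{Ph}). For fixed $\eta$, the factors $1-\eps a_j/b$ can then be replaced by $1$ at a cost $o(1)$. Adding $I_1$, we obtain $\langle\Theta,D_\eta\Xi\rangle$.
\end{Proof}

\section{Proof of Theorem \ref{local}}\label{prooflocal}
We work along a subsequence given by Proposition \ref{field}.

\subsection{Derivation of the equations}
\begin{lem}\label{equation}
Almost surely, $u$ solves (\ref{sys}).
\end{lem}

\begin{Proof}
A {\it word} is a finite product of operators $\beta_t(\psi)$ and $\beta_t^*(\psi)$, with $t\in\A$ and $\psi\in\mathcal{C}_c^\infty(\R^3)$ real. For a word $P$, let $P(u)$ be the corresponding product of the numbers $\int\psi u_t$ and their conjugates. By Lemma \ref{stable}, $P\Psi$ is admissible, and (\ref{wick}) applies to products of words and $D_\eta$, since each $\beta$ can be replaced by $\alpha$ in the limit.

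Proposition \ref{comm}, with $\eta$ fixed, allows us to move a letter from one argument of $K$ to the other at a cost $O(1)$. Once all letters have left the second argument, the form vanishes by (\ref{K2}). Thus
\begin{equation}\label{words}
K(P\Psi)=O(1)\qquad\text{for every word }P.
\end{equation}

Fix $s$ and $\phi$ as in Section \ref{dressed}, and let $\beta=\beta_s(\phi)$. We apply Proposition \ref{comm} to the pairs $(\Theta,\Xi)=(\beta\Psi,\Psi)$ and $(\Psi,\beta^*\Psi)$. By (\ref{K2}), up to errors whose upper limit is at most $C\sqrt\eta$,
$$K(\beta\Psi)=-\langle\beta\Psi,D_\eta\Psi\rangle,\qquad K(\beta^*\Psi)=\langle\Psi,D_\eta\beta^*\Psi\rangle .$$
By (\ref{wick}), the two scalar products have the same limit, namely $\E\big[d_\eta(u)\int\phi\,\ov{u_s}\big]$. As $\eta$ is arbitrary, $K(\beta\Psi)+K(\beta^*\Psi)\to0$. Both terms are bounded from below by $-C\delta_\eps$, so
\begin{equation}\label{soft}
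K(\beta\Psi)\longrightarrow0 .
\end{equation}

Now let $P$ be a word which lowers the number of particles by one. On functions of $N-1$ variables, $K+\delta_\eps$ is nonnegative. The Cauchy--Schwarz inequality for this form, (\ref{words}) and (\ref{soft}) give $K(P\Psi,\beta\Psi)\to0$. Proposition \ref{comm} with $(\Theta,\Xi)=(P\Psi,\Psi)$ then yields
$$\big|\E\big[\ov{P(u)}\,d_\eta(u)\big]\big|\leq C\sqrt\eta .$$
Let $d(u)=\int u_s\,\cL_s[u]\phi$. Then
$$|d_\eta(u)-d(u)|\leq C\|u\|_{L^{12/5}(S)}^2\,\|\omega_\eta*(\phi u_s)-\phi u_s\|_{L^6}.$$
The right-hand side tends to $0$ with $\eta$. Since $\|u\|_{L^2(S)}$ is bounded, it is dominated by the integrable variable $C\|u\|_{H^1(S)}^{3/2}$. Hence
$$\E\big[\ov{P(u)}\,d(u)\big]=0.$$
For all other words, this identity follows from the phase invariance of the law of $u$. The variables $P(u)$ span an algebra of bounded functions which is closed under conjugation and generates the $\sigma$-field of $u$. Therefore $d(u)=0$ almost surely. We conclude by using a countable dense set of functions $\phi$.
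\end{Proof}

By elliptic regularity, every $H^1_{\rm loc}$ solution of (\ref{sys}) belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$, and so to $\mathcal{C}^1$.

\subsection{Stability}
The next lemma prevents the limit from being the zero solution when a positive one exists.

\begin{lem}\label{stability}
Almost surely, $u$ is stable.
\end{lem}

\begin{Proof}
Fix $s$ and $\phi$ as before, and set
$$A=\int|\nabla\phi|^2+W_s\phi^2,\qquad T=\eps\sum_jg_j\phi(x_j)^2,\qquad G=(-A-T)_+ .$$
Here $\phi(x_j)$ is the value of $\phi$ at the position of $x_j$. The function $G$ is bounded, and $|\nabla_jG|\leq C\eps\mathbf{1}_{j\in J}$. We add one particle without symmetrizing, that is, we consider $Y=\phi(x)F(x,X)G(X)\Psi(X)$. By (\ref{K1}), and by (\ref{K2}) at fixed $x$,
$$-C\delta_\eps\leq K(Y)=\Big\langle\int\Big\{G^2|\nabla_x(\phi F)|^2+G^2\Big(W_s^\eps+\sum_jv_j\Big)\phi^2F^2+\phi^2\sum_j|\nabla_j(FG)|^2\Big\}dx\Big\rangle .$$
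We expand the squares and use $|\nabla_jF|\leq|\nabla f_j|$ and $|\nabla_xF|\leq\sum_j|\nabla f_j|$. The terms containing $\nabla_jG$, and the term containing $\nabla\phi\cdot\nabla_xF$, are $\lesssim\eps+b$ by (\ref{gradf}). The cross terms in $|\nabla_xF|^2$ satisfy
$$\sum_{j\neq k\in J}\int|\nabla f_j|\,|\nabla f_k|\,dx\leq C\eps^2b\sum_{j\neq k\in J}|x_j-x_k|^{-2},$$
and their expectation is $O(b)$ by (\ref{Th1}). By (\ref{vol}) and (\ref{scaten}), what remains is at most
$$\Big\langle G^2\Big(A+\sum_j\int\phi^2\big(2|\nabla f_j|^2+v_jf_j^2\big)dx\Big)\Big\rangle+o(1)=\langle G^2(A+T)\rangle+o(1).$$
Since $G^2(A+T)=-G^3$, we obtain $\langle G^3\rangle\to0$.

By (\ref{wick}), the moments of $T$ converge to those of the bounded variable $\sum_tg_{st}\int\phi^2|u_t|^2$. So $T$ converges in law, and $A+\sum_tg_{st}\int\phi^2|u_t|^2\geq0$ almost surely. It remains to let $\phi$ run through a countable dense set.
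\end{Proof}

\subsection{Positivity}
\begin{lem}\label{positivity}
If $\Psi\geq0$, then almost surely $|u|=(|u_s|)_s$ is a stable solution of (\ref{sys}).
\end{lem}

\begin{Proof}
Fix a ball $S$ of $\X$. Let $\psi$ be a complex function with $|\psi|\leq\mathbf{1}_S$, and let $G$ be a real polynomial in finitely many observables $\eps\sum_j\chi(x_j)$, with $\chi\in\mathcal{C}_c(\X)$ real. Since $\Psi\geq0$, we have pointwise
$$|G\,\alpha(\psi)^k\Psi|\leq|G\,\alpha(\mathbf{1}_S)^k\Psi|.$$
Taking norms and using (\ref{wick}),
$$\E\big[G(u)^2|\langle\psi,u\rangle|^{2k}\big]\leq\E\big[G(u)^2|\langle\mathbf{1}_S,u\rangle|^{2k}\big],$$
where $G(u)$ is the same polynomial in the bounded variables $\int\chi|u|^2$. These polynomials are dense among the square integrable functions of $|u|$. So the inequality between the moments also holds conditionally on $|u|$.

Let $\mathbb{P}_w$ be the conditional law of $u$ given $|u|=w$. For almost every $w$, it is carried by solutions of (\ref{sys}) with modulus $w$. Letting $k\to\infty$, we get, for almost every $w$,
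\begin{equation}\label{sup}
\|\langle\psi,u\rangle\|_{L^\infty(\mathbb{P}_w)}\leq\|\langle\mathbf{1}_S,u\rangle\|_{L^\infty(\mathbb{P}_w)} .
\end{equation}
This holds first for a countable $L^2$-dense set of functions $\psi$, and then for all of them by continuity.

Choose $u^0$ in the support of $\mathbb{P}_w$ for the topology of $L^2(S)$. Then $|u^0|=w$ on $S$. Take $\psi=u^0/|u^0|$ on $S\cap\{w>0\}$ and $\psi=0$ elsewhere. The left-hand side of (\ref{sup}) is then at least $\int_Sw$. Consequently, after multiplication by constant phases, there are solutions $u^n$ of (\ref{sys}) with $|u^n|=w$ and $\int_Su^n\to\int_Sw$. Then
$$\int_S|u^n-w|^2=2\int_Sw\,(w-{\rm Re}\,u^n)\leq2\sup_Sw\int_S(w-{\rm Re}\,u^n)\longrightarrow0 .$$
All the $u_s^n$ solve the same linear equation $\cL_s[w]u^n_s=0$. Hence $\cL_s[w]w_s=0$ in $S$, and $S$ is arbitrary. Stability depends only on the modulus, so it follows from Lemma \ref{stability}.
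\end{Proof}

\subsection{Uniqueness of the limit}
The following argument is of Brezis--Oswald type \cite{BO}. The versions in \cite{ANS,G} use decay at infinity. As in \cite{B}, no condition at infinity is needed here.

\begin{lem}\label{unique}
System (\ref{sys}) has at most one stable solution with nonnegative components.
\end{lem}

\begin{Proof}
Let $h$ and $\tilde h$ be two such solutions. Put $w_s=h_s-\tilde h_s$, $\rho_s=h_s^2-\tilde h_s^2$ and $p_s=\sum_tg_{st}\rho_t$. Then
$$\cL_s[\tilde h]w_s=-p_sh_s,\qquad\cL_s[h]w_s=-p_s\tilde h_s.$$
For real $\chi\in\mathcal{C}_c^\infty(\R^3)$, we test both stability inequalities with $\chi w_s$:
$$\int\chi^2p_sh_sw_s\leq\int|\nabla\chi|^2w_s^2,\qquad\int\chi^2p_s\tilde h_sw_s\leq\int|\nabla\chi|^2w_s^2.$$
Add these inequalities and sum over $s$. Since $w_s^2\leq|\rho_s|$ and $(g_{st})$ is positive definite,
$$\int\chi^2|\rho|^2\leq C\int|\nabla\chi|^2|\rho|.$$
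With $\chi=\theta^2$, the Cauchy--Schwarz inequality gives $\int\theta^4|\rho|^2\leq C\int|\nabla\theta|^4$. Take a standard cutoff $\theta$ equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. The right-hand side is $O(1/R)$, so $\rho=0$.
\end{Proof}

\subsection{End of the proof of Theorem \ref{local}}
If $\Psi$ is a ground state, so is $|\Psi|$. Let $u$ and $u'$ be their limiting fields along a common subsequence. Lemmata \ref{positivity} and \ref{unique} show that the nonnegative stable solution $h$ exists and that $|u'|=h$ almost surely.

The states $\Psi$ and $|\Psi|$ give the same distribution to the particles. By (\ref{wick}), for each $\chi\in\mathcal{C}_c(\X)$, the variables $\int\chi|u|^2$ and $\int\chi|u'|^2$ have the same moments. Hence $|u|=h$ almost surely as well.

By the strong maximum principle, each $h_s$ is either zero or positive everywhere. In the second case, Lemma \ref{equation} shows that $\kappa=u_s/h_s$ satisfies ${\rm div}(h_s^2\nabla\kappa)=0$, and $|\kappa|=1$. Testing with $\chi\bar\kappa$ and taking real parts, we find $\int\chi h_s^2|\nabla\kappa|^2=0$ for every real test function $\chi$. Thus $u_s=e^{i\theta_s}h_s$ with constant phases $\theta_s$.

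These phases cancel in the blocks of (\ref{dF}) considered in the theorem. The limit does not depend on the subsequence, so the whole sequence converges.\hfill$\rule{.3\baselineskip}{.35\baselineskip}$

\section{Proof of Theorem \ref{main}}\label{proofmain}
\subsection{Prescribed chemical potential}\label{gc}
The minimizer $N_L$ exists. Indeed, $V(\cdot/L)\geq\mu+1$ outside a bounded set, and $n$ particles in this set have interaction energy at least $c_Ln^2-Cn$.

We prove a little more than (i). Let $L\to\infty$ along a sequence, let $x_L\to x_0$ with $\nabla V(x_0)\neq0$, and put $\mu_L=V(x_L)$. Let $\Psi_L$ be a ground state of $H_{L,N}$, where $N$ depends on $L$ and satisfies
\begin{equation}\label{almost}
E_L(N\pm1)-E_L(N)\mp\mu_L\geq-o(L^{-2/3}).
\end{equation}
We claim that ${\rm Err}_{k,R}(\Psi_L,x_L)\to0$.

Define $\ell$ at the point $x_L$ and let $\eps=1/\ell$. In the variable $x$ of $Lx_L+\ell x$, the operator $\ell^2(H_{L,n}-\mu_Ln)$ becomes $H_n^\eps$, with $m=1$ and
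$$W^\eps(x)=\ell^2\big(V(x_L+\ell x/L)-V(x_L)\big)\longrightarrow\nu\cdot x\qquad\text{locally uniformly}.$$
Since $V$ is $\mathcal{C}^1$ and bounded from below, $V(y)-V(x_L)\geq-C|y-x_L|$ for all $y$. So $W^\eps\geq-C|x|$, and (H1) holds. (H2) holds because $a>0$, and (H3) is (\ref{almost}).

By (\ref{P2}), the function $(4\pi a)^{-1/2}q(\nu\cdot x)$ is a positive solution of (\ref{sys}), so it equals $h$. The rescaling multiplies the kernel of $\gamma^{(k)}$ by $\ell^{3k}$, and $\eps^k\ell^{3k}=\ell^{2k}$. The claim, and with it (i), follows from Theorem \ref{local}.

\subsection{Prescribed number of particles}
We write $\mu_N=E_L(N)-E_L(N-1)$, fix $\theta>0$, and take $L$ large.

\paragraph{1$^{\rm st}$ step: bounds on $\mu_N$.}
Since $v\geq0$, the operator $(N-1)H_{L,N}$ dominates the sum of the $N$ operators obtained by deleting one particle. Hence $\mu_N\geq E_L(N)/N>0$.

Placing the particles in well separated unit balls gives $E_L(N)\leq CL^3$ for $N\leq cL^3$. Thus $\sum_{N\leq cL^3}\mu_N\leq CL^3$, and at most $\theta L^3$ of these $N$ have $\mu_N>\mu_+:=C/\theta$.

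Next, cover $\{V(\cdot/L)\leq1\}$ by at most $\theta L^3/2$ disjoint cubes of a fixed large side $\sigma$. If $N\geq\theta L^3$, at least half of the particles either lie outside these cubes or share a cube with another particle. By (\ref{two}) with $\eps=1$, we get $E_L(N)\geq\mu_-N$ for some $\mu_->0$ independent of $L$. So $\mu_N\in[\mu_-,\mu_+]$ for all $N\leq cL^3$ except at most $2\theta L^3$ of them.

\paragraph{2$^{\rm nd}$ step: $\mu_N$ has no large upward jumps.}
Let $\Pi$ be the projection of $\R$ onto $[\mu_-/2,\mu_+]$. We claim that
\begin{equation}\label{up}
\sup_{N\geq1}\big(\Pi\mu_{N+1}-\Pi\mu_N\big)_+=o(L^{-2/3}).
\end{equation}
Otherwise there are $\tau>0$ and a sequence of pairs $(L,N)$ such that $\mu_L=\Pi\mu_N$ and $\mu_L+\tau L^{-2/3}$ both lie in $[\mu_N,\mu_{N+1}]$. Choose $x_L$ with $V(x_L)=\mu_L$. Along a subsequence, $x_L\to x_0$ with $\nabla V(x_0)\neq0$.

Both chemical potentials satisfy (\ref{almost}). We can therefore apply Theorem \ref{local} twice to the same ground states, with the rescaling of Section \ref{gc}. The limiting potentials are $\nu\cdot x$ and $\nu\cdot x-\tau'$, where $\tau'=\tau|\nabla V(x_0)|^{-2/3}$. This gives $q(y)=q(y-\tau')$ for all $y$, which contradicts (\ref{P2}).

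\paragraph{3$^{\rm rd}$ step: counting.}
There is $\tau>0$ such that, for large $L$, the estimate in (ii) holds whenever
$$\mu_N\in[\mu_-,\mu_+]\qquad\text{and}\qquad\mu_{N+1}\geq\mu_N-\tau L^{-2/3}.$$
If not, we could let $\tau\to0$ and obtain a sequence satisfying (\ref{almost}) with $\mu_L=\mu_N$ for which the claim of Section \ref{gc} fails.

If the first condition holds and the second fails, then $\Pi\mu_N-\Pi\mu_{N+1}\geq\tau L^{-2/3}$. On the other hand, telescoping and (\ref{up}) give
$$\sum_{N\leq cL^3}\big(\Pi\mu_N-\Pi\mu_{N+1}\big)_+\leq\mu_++o(L^{3-2/3}).$$
So this happens for only $o(L^3)$ values of $N$. In total there are at most $2\theta L^3+o(L^3)$ exceptions. Since $\theta$ is arbitrary, (ii) is proved.\hfill$\rule{.3\baselineskip}{.35\baselineskip}$

\subsection{Proof of Corollary \ref{cor}}
In both cases (H3) holds with $\delta_\eps=0$. For (a), the variable $x$ of $\varrho\nu+\ell x$ leads to $\eps=\lambda/\ell\to0$ and $W^\eps=\nu\cdot x+\ell^4|x|^2$, and we conclude as in Section \ref{gc}. For (b), we have
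$$W_s^\eps(x)=L^{2/3}\big(V_s(x_0+L^{-2/3}x)-\mu_s\big)\geq-C|x|.$$
This tends locally uniformly to $\nabla V_s(x_0)\cdot x$ if $s\in\A$, and to $+\infty$ otherwise. So Theorem \ref{local} applies.\hfill$\rule{.3\baselineskip}{.35\baselineskip}$

\end{document}
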